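\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\title[Large deviations for correlated Gaussian matrices]{Large deviations for the largest eigenvalue of Gaussian matrices with arbitrary correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ma}{\mathcal{M}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\Ea}{\mathcal{E}}
\newcommand{\Wa}{\mathcal{W}}
\newcommand{\Ka}{\mathcal{K}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\oP}{o_{\PP}}
\newcommand{\OP}{O_{\PP}}
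\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\begin{abstract}
We compute the large deviation rate of the upper tail of the largest eigenvalue of an $N\times N$ symmetric matrix with jointly Gaussian entries. No structure is imposed on the mean or on the covariance. After normalization, we only ask that the covariance operator have norm $o((\log N)^{-4})$. It follows that, among centered matrices with given variance parameters, the GOE has the heaviest tail.\\
Most of the work goes into two auxiliary results: a change of variables in the Gaussian form of the rank one spherical integral, and a Wick formula which holds for any law on the sphere after a mild reweighting.
\end{abstract}

\maketitle

\section{Introduction}

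The object of this paper is the general real symmetric $N\times N$ matrix with jointly Gaussian entries,
\[ X=X(g)=A_0+\sum_{i=1}^k g_iA_i , \]
where the $A_i$ are deterministic symmetric matrices and $g$ has the standard Gaussian law $\gamma$ on $\RR^k$. All these data may depend on $N$. We look for the probability that the largest eigenvalue $x_N^*$ of $X$ is macroscopically larger than its typical value.

So far this question has been answered one model at a time. The GOE was treated in \cite{BDG}, and its rank one deformations by Ma\"{\i}da \cite{Mai}, using the asymptotics of rank one spherical integrals \cite{GM}. Guionnet and Husson \cite{GH} turned these integrals into a tilting method. It has been applied to sub-Gaussian entries \cite{AGH,CDG}, to full rank deformations \cite{McK,BG} and to variance profiles \cite{Hus,DGH}. The closest work to ours is by Guionnet, Husson and Reker. They obtained a large deviation principle for matrices with correlated entries of Kronecker type, that is, built from finitely many GOE or GUE matrices with coefficients of fixed size \cite{GHR1}. They then treated polynomials in such matrices \cite{GHR2} (see \cite{Aus} for Haar unitaries).

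The typical behaviour, on the other hand, is understood with no structure at all, by the work of Bandeira, Boedihardjo and van Handel \cite{BBH} (see also \cite{BCSH}). Let $X_{\rm free}=A_0\otimes 1+\sum_i A_i\otimes s_i$, where $(s_i)$ is a free semicircular family with trace $\tau$, and let $r_N$ be the top of its spectrum. Outside this spectrum, $G(z)=(\mathrm{id}\otimes\tau)(z-X_{\rm free})^{-1}$ solves the Dyson equation \cite{HT}
\begin{equation}\label{dyson}
G(z)^{-1}=z-A_0-\eta(G(z)),\qquad \eta(M):=\sum_{i=1}^k A_iMA_i .
\end{equation}
If the covariance of $X$ is small, then $x_N^*\le r_N+o(1)$ with high probability. We work in essentially the same generality. Write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms. We assume that there are constants $c_0,r$ and a sequence $n=n_N$ such that, for all matrices $M$,
\begin{equation}\tag{H}\label{H}
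\begin{gathered}
\|A_0\|\le c_0,\qquad \|\eta(1)\|\le c_0,\qquad \Var(\tr MX)\le \frac{c_0}{n}\|M\|_2^2,\\
n/(\log N)^4\to\infty,\qquad r_N\to r .
\end{gathered}
\end{equation}
The number $n$ will be the scale of the deviations. It equals $N$ for the deformed Gaussian ensembles, the Gaussian variance profiles and the Kronecker matrices above, but it may be much smaller.

Our starting point is the computation of the spherical integral in \cite{GM} and \cite[Lemma 2.3]{Mai}. There the uniform vector is replaced by a Gaussian vector $\phi$ whose covariance is a resolvent of the matrix, and any excess of mass is carried by the top eigenvector. This suggests studying the joint weight
\begin{equation}\label{weight}
\det(x-X)^{1/2}\,e^{-\frac12\ip{\phi}{(x-X)\phi}}\,\gamma(dg)\,d\phi .
\end{equation}
Two difficulties are new. Averaging over $g$, as in \cite{GH}, produces a quartic form in $\phi$ which is no longer a function of a few overlaps. Moreover, an error $e^{o(N)}$ is fatal when $n\ll N$, so only ratios can be estimated. In informal terms, we prove the following.

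\begin{theo}\label{rough}
Under \eqref{H}, for $x>r$, the exponential rate of $\PP(x_N^*\ge x)$ in the scale $n$ is the mountain pass height of an explicit function of $G(x)$ and $\eta$. If these heights converge and $r$ is not an isolated outlier, then $x_N^*$ satisfies a large deviation principle in the scale $n$.
\end{theo}

Complex Hermitian matrices are covered, since they can be viewed as real symmetric matrices of size $2N$. So are norms of rectangular matrices, by the usual symmetric dilation. We do not study the downward deviations of an isolated outlier.

The formula has the following consequence. Let $I_{\rm GOE}(x)=\frac12\int_2^x\sqrt{y^2-4}\,dy$.

\begin{cor}\label{extremal}
Assume \eqref{H}, $\EE X=0$, $\EE X^2\le 1$, and $\Var\ip{u}{Xu}\le 2/n$ for every unit vector $u$. Then, for $x>2$,
\[ \limsup_{N\to\infty}\frac1n\log\PP(x_N^*\ge x)\le -I_{\rm GOE}(x). \]
If moreover $\EE X^2=1$ and $n/N\to1$, the limit exists and equals $-I_{\rm GOE}(x)$.
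\end{cor}

Thus no pattern of correlations gives a heavier tail than the GOE of size $n$. Combining \cite{BBH} with Gaussian concentration only gives the rate $(x-2)^2/4$, whereas $I_{\rm GOE}(x)\sim\frac23(x-2)^{3/2}$ near the edge. For independent entries, the extremality of Wigner matrices was discovered by Brailovskaya and van Handel \cite{BH}, in a nonasymptotic form which also covers small deviations.

Section \ref{sec:transport} studies how the weight \eqref{weight} changes when $\phi$ is moved by an affine map. Section \ref{sec:wick} shows that the top eigenvector may be assumed to obey the Wick formula. Theorem \ref{rough} is stated precisely as Theorem \ref{main} and proved in Section \ref{sec:ldp}. The short Section \ref{sec:cor} deduces Corollary \ref{extremal}.

\section{Transport of the Gaussian integral}\label{sec:transport}

From now on we assume \eqref{H} and fix $x>r$ and $0<\delta<(x-r)/10$. We write $G=G(x)$. For large $N$ this matrix is positive, and $G$ and $G^{-1}$ are bounded in norm. With $\ip{M}{M'}=\tr M^TM'$, we put
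\begin{gather*}
|M|_K^2=\sum_{i=1}^k\ip{A_i}{M}^2,\qquad Q(m)=|mm^T|_K^2,\qquad a_N(x)=-\frac1n\log\PP(x_N^*\ge x),\\
q(m,D)=Q(m)+4\ip{m}{\eta(D)m}+2\ip{D}{\eta(D)}.
\end{gather*}

We first regularize \eqref{weight}. Let
\[ f(\lambda)=\frac1{\max(x-\lambda,\delta)},\qquad \ell(\lambda)=(x-\lambda)f(\lambda)-1-\log f(\lambda). \]
Then $\ell'=-f$, the function $\ell$ is concave, and $\ell(\lambda)=\log(x-\lambda)$ for $\lambda\le x-\delta$. Define
\[ \Ma(g,\phi)=(2\pi)^{-\frac{k+N}2}\exp\Big\{-\frac{|g|^2}2+\frac12\tr\ell(X)-\frac12\ip{\phi}{(x-X)\phi}\Big\}. \]
We also write $\Ma$ for the measure with this density, and $Z$ for its marginal in $\phi$. Their total mass may be infinite. However, on $\{x_N^*\le x-\delta\}$ the measure $\Ma$ is $\gamma(dg)$ times the centered Gaussian law with covariance $f(X)$. In particular,
\begin{equation}\label{mass}
\Ma(E\times\RR^N)=\gamma(E)\quad\text{if } E\subset\{x_N^*\le x-\delta\}.
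\end{equation}

Let now $g$ have a law $\nu=\nu_N$ with relative entropy $H(\nu|\gamma)=O(n)$, and let $z$ be an independent standard Gaussian vector of $\RR^N$. We set
\[ R=f(X(g)),\qquad \phi_0=R^{1/2}z . \]
The symbols $\oP$ and $\OP$ refer to orders of magnitude in probability. Constants $C$ never depend on $N$. They may depend on $\delta$ unless we say otherwise.

\begin{defi}
A \emph{field} is a random vector $\phi=T\phi_0+\zeta$, where $T$ is deterministic and invertible, $\zeta$ is a function of $g$, and
\[ \|T\|\le C,\qquad \|T-1\|_1\le Cn,\qquad |\zeta|^2\le Cn. \]
For a deterministic sequence $\beta_N$, we write $\phi\prec\beta_N$ if there is $\epsilon_N\to0$ such that $\PP(\phi\in E)\le e^{n(\beta_N+\epsilon_N)}Z(E)+\epsilon_N$ for all Borel sets $E$.
\end{defi}

The link with the largest eigenvalue is given by the next statement.

\begin{prop}\label{barrier}
Let $\chi_u=T_u\phi_0+\zeta_u$, $u\in[0,1]$, be fields with $T_0=1$, $\zeta_0=0$ and
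\begin{equation}\label{path}
\|T_u\|\le c_1,\qquad \|T_u-T_w\|_2^2+|\zeta_u-\zeta_w|^2\le c_1n(u-w)^2 .
\end{equation}
Suppose that $\chi_u\prec\beta_N(u)$ for every $u$. There is $u_0>0$, depending only on $c_0$, $c_1$ and $x-r$, with the following property. For every large enough fixed integer $p$, there are integers $j=j_N\in[u_0p,p]$ such that
\[ \min_{0\le i\le j}\beta_N(i/p)\ge -o(1), \]
and, whenever $j<p$,
\[ \beta_N(j/p)\ge a_N(x-4\delta)-o(1). \]
\end{prop}

\begin{rmk}
In words, $\beta_N$ cannot become negative along the path before it has climbed to the level of the large deviation rate. The proof is an intermediate value argument, in the spirit of the one used for the lower bound in \cite{CDG}. Here it will give both bounds.
\end{rmk}

To use Proposition \ref{barrier} we must compute $\beta_N$. For a field $\phi=T\phi_0+\zeta$, let $\La(\phi)$ be the logarithm of the density of the law of $(g,\phi)$ with respect to $\Ma$, evaluated at $(g,\phi)$. Let also
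\[ \Wa(\phi)=\frac12\ip{G^{-1}}{\zeta\zeta^T+D}-\frac18q(\zeta,D),\qquad\text{where } D=TGT^T-G. \]

\begin{lem}\label{transport}
Let $\phi$ and $\phi'$ be fields with $\phi'=S\phi+b$, where $S$ is invertible and $S,b$ are deterministic. If
\[ \La(\phi)-\log|\det S|+\Wa(\phi')-\Wa(\phi)\le n\beta_N+\oP(n), \]
then $\phi'\prec\beta_N$.
\end{lem}

\subsection{Preliminary estimates}
\mbox{}\\

\noindent\textbf{Results from the literature.}
\begin{itemize}
\item By \cite[Section 2]{BBH}, under \eqref{H} and for $g$ of law $\gamma$,
\begin{equation}\label{free}
\EE(x_N^*-r)_+\to0,\qquad \|\EE(w-X)^{-1}-G(w)\|\to0\quad\text{if }\operatorname{Im}w>0 .
\end{equation}
Also $\|X_{\rm free}\|\le\|A_0\|+2\|\eta(1)\|^{1/2}$.
\item Talagrand's inequality \cite{Tal} couples $g\sim\nu$ with $g^\circ\sim\gamma$ so that $\EE|g-g^\circ|^2\le2H(\nu|\gamma)$. We take $z$ independent of this pair, and write
\[ X^\circ=X(g^\circ),\quad R^\circ=f(X^\circ),\quad \phi^\circ=(R^\circ)^{1/2}z,\quad \Omega=\{x_N^*(g^\circ)\le r+\delta\}. \]
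By \eqref{free}, $\PP(\Omega)\to1$.
\item A probability measure with a log-concave density with respect to $\gamma$ satisfies the Poincar\'e inequality $\Var F\le\EE|\nabla F|^2$ \cite{BL}.
\item For $F$ with values in a normed space, and $g,g'$ independent of law $\gamma$, one has $\EE\|F(g)-\EE F\|\le\frac\pi2\EE\|dF(g)g'\|$ \cite{Pis}. For symmetric $N\times N$ matrices $Y_j$, the noncommutative Khintchine inequality reads $\EE\|\sum g_jY_j\|\le C\sqrt{\log N}\,\|\sum Y_j^2\|^{1/2}$.
\item For a tensor $\Ca=(\Ca_{abcd})$ with indices in $\{1,\dots,N\}$, let $\|\Ca\|_{ac|bd}$ be the operator norm of the \emph{flattening} with rows $(a,c)$ and columns $(b,d)$, and similarly for the other splittings. The matrix $Y_{ab}=\sum_{c,d}\Ca_{abcd}(z_cz_d-\mathbf 1_{c=d})$ satisfies
\begin{equation}\label{chaos}
(\EE\|Y\|^4)^{1/4}\le C\log N\,\max\big(\|\Ca\|_{a|bcd},\|\Ca\|_{acd|b},\|\Ca\|_{ac|bd},\|\Ca\|_{ad|bc}\big).
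\end{equation}
This is the iterated Khintchine inequality \cite{HP,BLNH}, applied after decoupling by the previous item. We have also used that the moments of a vector valued Gaussian polynomial of bounded degree are equivalent.
\end{itemize}
We shall also use that $\|h(X)-h(X')\|_2\le \mathrm{Lip}(h)\|X-X'\|_2$ for symmetric matrices.

\begin{fact}\label{ineq}
The following hold.
\begin{enumerate}
\item[(a)] $\|\sum h_iA_i\|_2^2\le c_0|h|^2/n$, and $0\le\sum_{i,j}\ip{A_i}{A_j}A_iA_j\le c_0^2/n$.
\item[(b)] $\|\eta(M)\|\le c_0\min(\|M\|,\|M\|_2/\sqrt n,\|M\|_1/n)$, and $\|\eta(M)\|_2\le\|\eta(1)\|\,\|M\|_2$.
\item[(c)] If $\chi$ is Gaussian with mean $b$ and covariance $\Gamma$, then
\[ \EE|\chi\chi^T-M|_K^2=|bb^T+\Gamma-M|_K^2+4\ip{b}{\eta(\Gamma)b}+2\ip{\Gamma}{\eta(\Gamma)}. \]
\item[(d)] If $(\chi,\chi')$ is jointly Gaussian then, with $C$ depending only on $c_0$,
\[ \EE|\chi\chi^T-\chi'\chi'^T|_K^2\le C\,\EE|\chi-\chi'|^2\Big(\|\Cov(\chi+\chi')\|+\frac1n|\EE(\chi+\chi')|^2\Big). \]
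\end{enumerate}
\end{fact}

\begin{proof}
By \eqref{H}, $|M|_K^2\le c_0\|M\|_2^2/n$. Equivalently, the Gram matrix $(\ip{A_i}{A_j})$ is at most $c_0/n$. This gives (a).

For a unit vector $u$, the matrix $V_u$ with columns $A_iu$ satisfies $\|V_u\|_2^2\le c_0$ and $\|V_u\|^2\le c_0/n$. The first part of (b) follows from $\ip{u}{\eta(M)w}=\ip{V_uV_w^T}{M}$. The second follows from $\ip{M'}{\eta(M)}=\sum\ip{A_iM'}{MA_i}$ and the Cauchy--Schwarz inequality.

Point (c) is the formula for the mean and variance of a Gaussian quadratic form. For (d), write $\chi-\chi'=b+Bz$ and $\chi+\chi'=b'+B'z$, with $z$ standard. The left side is $\sum_i\EE\ip{b+Bz}{A_i(b'+B'z)}^2$. Up to a numerical factor this is at most
\[ |bb'^T|_K^2+|BB'^T|_K^2+\ip{BB^T}{\eta(b'b'^T)}+\ip{bb^T+BB^T}{\eta(B'B'^T)}, \]
and we conclude by \eqref{H} and (b).
\end{proof}

In particular, $x_N^*$ is a $\sqrt{c_0/n}$-Lipschitz function of $g$, and
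\begin{equation}\label{coupling}
\|X-X^\circ\|_2+\|R-R^\circ\|_2+\|R^{1/2}-(R^\circ)^{1/2}\|_2=\OP(1).
\end{equation}
Fact \ref{ineq} also bounds the flattenings of the tensor $\Ka_{abcd}=\sum_i(A_i)_{ab}(A_i)_{cd}$:
\begin{equation}\label{flat}
\|\Ka\|_{ab|cd}\le \frac{c_0}n,\qquad \|\Ka\|_{ac|bd}=\|\Ka\|_{ad|bc}\le c_0,\qquad \|\Ka\|_{a|bcd}\le\frac{c_0}{\sqrt n}.
\end{equation}
The last bound holds whichever index is isolated.

\begin{lem}\label{average}
Let $T,B$ be deterministic matrices of bounded norm, with $\|B\|_1\le Cn$. Then
\[ \|\eta(T(R-G)T^T)\|=\oP(1),\qquad \ip{B}{R-G}=\oP(n). \]
\end{lem}

\begin{proof}
Write $R-G=(R-R^\circ)+(\EE R^\circ-G)+(R^\circ-\EE R^\circ)$. The first term is handled by \eqref{coupling}, Fact \ref{ineq}(b) and $\|B\|_2\le C\sqrt n$.

For $y>0$, on $\Omega$ we have $\|R^\circ-(x+iy-X^\circ)^{-1}\|\le Cy$. Also $\|G-G(x+iy)\|\le Cy$. Hence \eqref{free} gives $\|\EE R^\circ-G\|\to0$, which handles the second term.

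For the third, the map $g^\circ\mapsto R^\circ$ is $C/\sqrt n$-Lipschitz for $\|\cdot\|_2$. So $\Var\ip{B}{R^\circ}\le C$. The partial derivatives $Y_j$ of $TR^\circ T^T$ satisfy $\sum_j\ip{Y_j}{M}^2\le C\|M\|_2^2/n$. For a unit vector $u$, and with $(e_a)$ the canonical basis, we get
\begin{align*}
\sum_j|\eta(Y_j)u|^2&=\sum_{a,j}\ip{Y_j}{\eta(e_au^T)}^2\le\frac Cn\sum_a\|\eta(e_au^T)\|_2^2\\
&=\frac Cn\sum_{i,i'}\ip{A_i}{A_{i'}}\ip{A_iu}{A_{i'}u}\le\frac C{n^2}.
\end{align*}
Pisier's inequality and the Khintchine inequality now give $\EE\|\eta(T(R^\circ-\EE R^\circ)T^T)\|\le C\sqrt{\log N}/n\to0$.
\end{proof}

\subsection{Proof of Lemma \ref{transport}}
\mbox{}\\

\noindent$\bullet$ \textbf{A change of variables.}
Let $y(\phi)\in\RR^k$ have coordinates $\frac12\ip{\phi}{A_i\phi}$. Up to an additive constant,
\[ \log\Ma(g,\phi)=-\frac12|g-y(\phi)|^2+\frac18Q(\phi)-\frac12\ip{\phi}{(x-A_0)\phi}+\frac12\tr\ell(X). \]
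Put $g'=g-y(\phi)+y(\phi')$ and $X'=X(g')$. The map $(g,\phi)\mapsto(g',\phi')$ is a diffeomorphism with Jacobian $|\det S|$, and it preserves $g-y(\phi)$.

By Fact \ref{ineq}(d), applied given $g$, we have $|g-g'|^2=\OP(n)$. Hence $\|X-X'\|_2=\OP(1)$. The gradient $-f(X)$ of $\tr\ell(X)$ is Lipschitz, so
\begin{align*}
\tr\ell(X)-\tr\ell(X')&=-\ip{R}{X-X'}+\OP(1)\\
&=-\frac12\sum_i\ip{A_i}{R}\ip{A_i}{\phi\phi^T-\phi'\phi'^T}+\OP(1).
\end{align*}
Introduce
\[ \Ea(\chi)=\frac12\ip{\chi}{(x-A_0)\chi}-\frac18|\chi\chi^T-R|_K^2 . \]
Let $\La'$ be the logarithm of the density of the law of $(g',\phi')$ with respect to $\Ma$, evaluated at $(g',\phi')$. We have shown that
\[ \La'=\La(\phi)-\log|\det S|+\Ea(\phi')-\Ea(\phi)+\OP(1). \]
Now $\PP(\phi'\in E,\ \La'\le t)\le e^tZ(E)$ for every $t$. It therefore suffices to prove that every field $\phi=T\phi_0+\zeta$ satisfies
\begin{equation}\label{energy}
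\Ea(\phi)-\Ea(\phi_0)=\Wa(\phi)+\oP(n).
\end{equation}

\noindent$\bullet$ \textbf{The mean given $g$.}
Let $D'=TRT^T-R$. By Fact \ref{ineq}(c), the conditional mean of $\Ea(\phi)-\Ea(\phi_0)$ is
\[ \frac12\ip{x-A_0-\eta(R)}{\zeta\zeta^T+D'}-\frac18\Big(|\zeta\zeta^T+D'|_K^2+4\ip{\zeta}{\eta(D')\zeta}+2\ip{D'}{\eta(D')}\Big). \]
Both $D$ and $D'$ have bounded operator norm and trace norm $O(n)$. Thus $|D'|_K=O(1)$ and $|\zeta\zeta^T+D'|_K^2=Q(\zeta)+O(\sqrt n)$. By Lemma \ref{average} and \eqref{dyson}, in operator norm,
\[ x-A_0-\eta(R)=G^{-1}+\oP(1),\qquad \eta(D')=\eta(D)+\oP(1). \]
The same lemma gives $\ip{G^{-1}}{D'-D}=\ip{T^TG^{-1}T-G^{-1}}{R-G}=\oP(n)$. Finally,
\[ \ip{D'}{\eta(D')}-\ip{D}{\eta(D)}=\ip{D+D'}{\eta(D'-D)}=\oP(n). \]
So the conditional mean is $\Wa(\phi)+\oP(n)$.\\

\noindent$\bullet$ \textbf{The variance given $g$.}
In this step $g$ is fixed, and all bounds are uniform in $g$. With $K(M)=\sum\ip{A_i}{M}A_i$, we have
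\[ \nabla^2\Ea(\chi)=x-A_0-\tfrac12K(\phi_0\phi_0^T-R)-\tfrac12K(\chi\chi^T-\phi_0\phi_0^T)-\eta(\chi\chi^T). \]
We claim that $\|\nabla^2\Ea(\chi)\|$ is $O(\log N)$ in $L^4$ for $\chi=\phi_0+s(\phi-\phi_0)$, uniformly in $s\in[0,1]$.

Let $\bar\chi=\chi-s\zeta$. The matrices $K(\phi_0\phi_0^T-R)$ and $\eta(\bar\chi\bar\chi^T-\Cov\bar\chi)$ are of the type considered in \eqref{chaos}. Their tensors come from $\Ka$ by permuting indices and applying bounded matrices to two of them. By \eqref{flat} they are $O(\log N)$ in $L^4$. Next, $0\le\eta(\chi\chi^T)\le2\eta(\bar\chi\bar\chi^T)+2\eta(\zeta\zeta^T)$, while $\eta(\Cov\bar\chi)$ and $\eta(\zeta\zeta^T)$ are bounded. Lastly, $\|K(\chi\chi^T-\phi_0\phi_0^T)\|_2$ is bounded in $L^2$ by Fact \ref{ineq}(a) and (d), hence in $L^4$. The claim follows.

The gradient of $\Ea(\phi)-\Ea(\phi_0)$ with respect to $\phi_0$ is
\[ T^T\big(\nabla\Ea(\phi)-\nabla\Ea(\phi_0)\big)+(T-1)^T\nabla\Ea(\phi_0). \]
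By the claim, the first vector has second moment $O(n\log^2N)$. The second vector is odd in $\phi_0$, hence centered. The Poincar\'e inequality bounds its second moment by $C\|T-1\|_2^2\log^2N=O(n\log^2N)$. Using the Poincar\'e inequality once more, the conditional variance of $\Ea(\phi)-\Ea(\phi_0)$ is $O(n\log^2N)=o(n^2)$. This proves \eqref{energy}. \hfill$\Box$

\subsection{Proof of Proposition \ref{barrier}}
\mbox{}\\

Let $\pi_\phi(dg)$ be the probability measure proportional to $\Ma(g,\phi)\,dg$, and let
\[ \Lambda(\phi)=\int x_N^*\,d\pi_\phi . \]
As $\ell$ is concave, $\pi_\phi$ satisfies the Poincar\'e inequality. So $x_N^*$ has variance at most $c_0/n$ under $\pi_\phi$. For large $N$ and every $\phi$, it lies within $\delta$ of $\Lambda(\phi)$ with $\pi_\phi$-probability at least $1/2$. By \eqref{mass},
\begin{equation}\label{Zbounds}
Z(\Lambda\le x-2\delta)\le2,\qquad Z(x-3\delta\le\Lambda\le x-2\delta)\le2e^{-na_N(x-4\delta)}.
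\end{equation}
Moreover, $\Lambda(\phi)$ is a function of $y(\phi)$. Its gradient in $y$ is the covariance of $x_N^*$ and $g$, which has norm at most $\sqrt{c_0/n}$. Hence
\begin{equation}\label{lip}
|\Lambda(\phi)-\Lambda(\phi')|\le\sqrt{c_0/n}\;|\phi\phi^T-\phi'\phi'^T|_K .
\end{equation}

\noindent$\bullet$ \textbf{The starting point.}
Apply the Poincar\'e inequality to the piecewise linear function of $x_N^*$ which equals $1$ below $r+\delta$ and $0$ above $r+2\delta$. This gives
\[ \pi_\phi(x_N^*\le r+\delta)\,\pi_\phi(x_N^*\ge r+2\delta)\le\frac{c_0}{n\delta^2}\,\pi_\phi(x_N^*\le r+2\delta). \]
If $\Lambda(\phi)>r+3\delta$, the second factor on the left is at least $1/2$. On $\Omega$, the law of $(g^\circ,\phi^\circ)$ coincides with $\Ma$. Integrating against $Z$ and using \eqref{mass}, we find
\begin{equation}\label{start}
\PP(\Lambda(\phi^\circ)>r+3\delta)\le\PP(\Omega^c)+\frac{2c_0}{n\delta^2}\longrightarrow0 .
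\end{equation}

\noindent$\bullet$ \textbf{The increments.}
Let $\chi_u^\circ=T_u\phi^\circ+\zeta_u$. We use \eqref{lip} and Fact \ref{ineq}(d), given $(g,g^\circ)$. Together with \eqref{coupling}, they show that $\Lambda(\chi_u)-\Lambda(\chi_u^\circ)=\oP(1)$. Since $\|R^\circ\|\le2/(x-r)$ on $\Omega$, they also give
\[ \EE\big[\mathbf 1_\Omega(\Lambda(\chi_u^\circ)-\Lambda(\chi_w^\circ))^2\big]\le c_2(u-w)^2, \]
where $c_2$ depends only on $c_0$, $c_1$ and $x-r$.

Take $u_0=\min(1/2,(x-r)/(32\sqrt{c_2}))$ and $p\ge32c_2/\delta^2$. Consider the absolute increments of the sequence $\Lambda(\chi^\circ_{i/p})$. With probability at least $7/8-o(1)$, they are all at most $\delta/2$. With probability at least $7/8-o(1)$, the first $\lfloor u_0p\rfloor$ of them sum to at most $(x-r)/4$.

Combine this with \eqref{start}. For large $N$, on an event of probability at least $1/2$, the sequence $\Lambda(\chi_{i/p})$ has absolute increments at most $\delta$, and for $i\le u_0p$ it stays below $r+4\delta+(x-r)/4<x-3\delta$.\\

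\noindent$\bullet$ \textbf{Conclusion.}
Let $i^*$ be the first $i$ with $\Lambda(\chi_{i/p})\ge x-3\delta$, and let $i^*=p$ if there is none. For some deterministic $j\in[u_0p,p]$, the above event and $\{i^*=j\}$ occur together with probability at least $1/(2p)$. In that case $\Lambda(\chi_{i/p})\le x-2\delta$ for all $i\le j$. If $j<p$, then also $\Lambda(\chi_{j/p})\ge x-3\delta$. Both assertions now follow from \eqref{Zbounds} and the definition of $\prec$. \hfill$\Box$

\section{A Wick formula after reweighting}\label{sec:wick}

Under the conditioning on $\{x_N^*\ge x\}$, we know nothing about the law of the top eigenvector. We show here that, at a negligible cost, any law on the sphere can be made to look Gaussian to the form $Q$.

\begin{prop}\label{wick}
Let $\nu_0$ be a probability measure on $\RR^k$, and let $\psi:\RR^k\to\RR^N$ be measurable with $|\psi|^2=n$. There is a probability measure $\nu\le e^{o(n)}\nu_0$ with the following properties. Let $m$ and $\Delta$ be the mean and covariance of $\psi$ under $\nu$. Then $\|\Delta\|=o(n)$. Moreover, let $b,T,B$ be deterministic, with $|b|^2=O(n)$ and $T,B$ bounded in norm. Then under $\nu$ the vector $\zeta=b+T(\psi-m)$ satisfies
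\[ \ip{\zeta}{B\zeta}=\ip{B}{bb^T+T\Delta T^T}+\oP(n),\qquad Q(\zeta)=q(b,T\Delta T^T)+\oP(n). \]
\end{prop}

Let $\omega=(n/\log^4N)^{1/6}\to\infty$, and choose $\theta=n/(\omega\log N)$ and $s^2=1/(\omega^2\log N)$. Then
\begin{equation}\label{scales}
\theta\to\infty,\qquad\theta\log N=o(n),\qquad s^2n=o(\theta),\qquad s^{-2}\sqrt n\log N=o(n).
\end{equation}
The first step is to make the first two moments rigid. Reweighting or conditioning with an entropy as potential is a known device, see \cite{BrH,BKS,Eld}.

\begin{lem}\label{rigid}
There is a probability measure $\nu\le(N+2)^\theta\nu_0$ such that, for every probability measure $\nu'$, the mean $m'$ and covariance $\Delta'$ of $\psi$ under $\nu'$ satisfy
\[ \frac{|m'-m|}{\sqrt n}+\frac{\|\Delta'-\Delta\|_1}n\le C\sqrt{H(\nu'|\nu)/\theta}. \]
\end{lem}

\subsection{Proof of Lemma \ref{rigid}}
\mbox{}\\

Consider the unit vector $v=(\psi/\sqrt n,1)/\sqrt2$ of $\RR^{N+1}$. For a probability measure $\mu$, put
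\[ \sigma_\mu=\EE_\mu vv^T+\frac1{N+1},\qquad \Psi(\mu)=\theta\tr(\sigma_\mu\log\sigma_\mu)-H(\mu|\nu_0). \]
Let $\hat\mu$ be the probability measure proportional to $e^{\theta\ip{v}{(\log\sigma_\mu)v}}\nu_0$. The spectrum of $\sigma_\mu$ lies in $[\frac1{N+1},\frac{N+2}{N+1}]$, so $\hat\mu\le(N+2)^\theta\nu_0$. For every $\mu'$,
\begin{equation}\label{bregman}
\Psi(\mu')=c(\mu)-H(\mu'|\hat\mu)+\theta\tr\sigma_{\mu'}(\log\sigma_{\mu'}-\log\sigma_\mu),
\end{equation}
where $c(\mu)$ does not depend on $\mu'$. The matrices $\sigma_\mu$ have trace $2$. By the quantum Pinsker inequality, the last term is therefore at least $\frac\theta4\|\sigma_{\mu'}-\sigma_\mu\|_1^2$.

Taking $\mu'=\hat\mu$ and $\mu'=\mu$, we get $\Psi(\hat\mu)\ge\Psi(\mu)+H(\mu|\hat\mu)$ whenever $\Psi(\mu)$ is finite. So $\Psi$ has the same supremum as on the tilts of $\nu_0$ by $e^{\theta\ip{v}{(\log\sigma)v}}$, where $\sigma$ has spectrum in the above interval. This family is compact and $\Psi$ is continuous on it. Hence $\Psi$ has a maximizer $\nu$, and necessarily $\hat\nu=\nu$ and $c(\nu)=\Psi(\nu)$.

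By \eqref{bregman}, the inequality $\Psi(\nu')\le\Psi(\nu)$ gives $\|\sigma_{\nu'}-\sigma_\nu\|_1^2\le4H(\nu'|\nu)/\theta$. It remains to read off the blocks of $\sigma_{\nu'}-\sigma_\nu$. \hfill$\Box$

\subsection{Proof of Proposition \ref{wick}}
\mbox{}\\

Take $\nu$ as in Lemma \ref{rigid}. Conditioning $\nu$ on an event of probability bounded below costs a bounded entropy. It thus moves the mean of $\psi$ by $o(\sqrt n)$, and its covariance by $o(n)$ in trace norm.

Apply this to the events on which $\ip{\zeta}{B\zeta}$ is above, or below, its mean by $\epsilon n$. Their probabilities must tend to zero, which is the first formula. In the same way $\ip{e}{\psi-m}=\oP(\sqrt n)$ for any deterministic unit vectors $e$. Since $|\psi-m|\le2\sqrt n$, it follows that $\|\Delta\|=o(n)$.

Let $\Gamma=T\Delta T^T$. Suppose that the second formula fails. Along a subsequence, one of the two events $\{\pm(Q(\zeta)-q(b,\Gamma))\ge\epsilon n\}$ then has probability at least $\epsilon$. Let $\nu_1$ be $\nu$ conditioned on this event. For $h\in\RR^N$, put
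\[ F(h)=\log\EE_{\nu_1}e^{\ip h\zeta},\qquad \mu_h=e^{\ip h\zeta-F(h)}\nu_1 . \]
Under $\mu_h$, the vector $\zeta$ has mean $b_h=\nabla F(h)$ and covariance $\Gamma_h=\nabla^2F(h)$, and $|b_h|^2+\tr\Gamma_h\le Cn$. We take $h=sz$, and $\EE$ now denotes the expectation in $z$. Every $\mu_h$ is carried by the chosen event. So it is enough, for a contradiction, to prove that
\begin{equation}\label{goal}
\EE\int Q(\zeta)\,d\mu_h=q(b,\Gamma)+o(n).
\end{equation}
Expanding moments in cumulants, we have
\begin{multline}\label{cumul}
\int Q(\zeta)\,d\mu_h=|b_hb_h^T+\Gamma_h|_K^2+4\ip{b_h}{\eta(\Gamma_h)b_h}+2\ip{\Gamma_h}{\eta(\Gamma_h)}\\
+4\sum_i\ip{\nabla^3F(h)}{A_ib_h\otimes A_i}+\ip{\nabla^4F(h)}{\Ka}.
\end{multline}

\noindent$\bullet$ \textbf{The first two cumulants.}
By convexity $\EE F(h)\ge0$. An integration by parts then gives
\[ \EE H(\mu_h|\nu)\le\EE\ip{h}{\nabla F(h)}+\log\frac1\epsilon=s^2\,\EE\tr\Gamma_h+\log\frac1\epsilon=o(\theta). \]
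By Lemma \ref{rigid}, $\EE|b_h-b|=o(\sqrt n)$ and $\EE\|\Gamma_h-\Gamma\|_1=o(n)$. Also $|\Gamma|_K^2\le C\|\Gamma\|=o(n)$. By \eqref{H} and Fact \ref{ineq}(b), the first three terms on the right of \eqref{cumul} have total expectation $q(b,\Gamma)+o(n)$.\\

\noindent$\bullet$ \textbf{The third cumulant.}
This term equals $4\int\sum_i\ip{b_h}{A_i\bar\zeta}\ip{\bar\zeta}{A_i\bar\zeta}\,d\mu_h$, where $\bar\zeta=\zeta-b_h$. Replacing the first $b_h$ by $b$ changes it by at most $C\sqrt n\,|b_h-b|$. For smooth $U$ with bounded derivatives,
\begin{equation}\label{ibp}
\EE\,\partial_c\partial_dU(sz)=s^{-2}\,\EE\big[U(sz)(z_cz_d-\mathbf 1_{c=d})\big].
\end{equation}
Hence
\[ \EE\sum_i\ip{\nabla^3F(h)}{A_ib\otimes A_i}=s^{-2}\,\EE\Big\langle b_h,\sum_i(\ip z{A_iz}-\tr A_i)A_ib\Big\rangle . \]
The last vector has second moment $2\sum_{i,j}\ip{A_i}{A_j}\ip{A_ib}{A_jb}$, which is bounded by Fact \ref{ineq}(a). The expression is thus $O(s^{-2}\sqrt n)=o(n)$.\\

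\noindent$\bullet$ \textbf{The fourth cumulant.}
The tensor $\Ka$ has two flattenings which may be of order one. We split it into two tensors, each of which has only one. Diagonalize the symmetric operator $\eta$ in an orthonormal basis $(B_j)$ of the $N\times N$ matrices:
\[ \Ka_{abcd}=\sum_j\lambda_j(B_j)_{ac}(B_j)_{bd}. \]
The flattenings which isolate one index have Gram matrix $\sum\lambda_j^2B_jB_j^T$ or $\sum\lambda_j^2B_j^TB_j$. By \eqref{flat} both are at most $c_0^2/n$, and the same is true of any partial sum.

Let $\Ka'$ be the sum over $|\lambda_j|>n^{-1/2}$, and let $\Ka''=\Ka-\Ka'$. The flattenings $ab|cd$ and $ad|cb$ of $\Ka'$ are the corresponding sums $\sum'\lambda_jB_j\otimes B_j$ and $\sum'\lambda_jB_j\otimes B_j^T$. Write $B\otimes B'=(B\otimes1)(1\otimes B')$ and use the Cauchy--Schwarz inequality. Both norms are at most
\[ \max\Big(\Big\|\sum\nolimits'|\lambda_j|B_jB_j^T\Big\|,\Big\|\sum\nolimits'|\lambda_j|B_j^TB_j\Big\|\Big)\le\frac{c_0^2}{\sqrt n}. \]
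It follows that $\|\Ka''\|_{ab|cd}\le C/\sqrt n$. By construction, $\|\Ka''\|_{ac|bd}\le1/\sqrt n$.

The tensor $\nabla^4F$ is symmetric, so we may apply \eqref{ibp} to any two indices. We choose $(b,d)$ for $\Ka'$ and $(b,c)$ for $\Ka''$. In each case we obtain $s^{-2}\EE\ip{\Gamma_h}{Y}$, where $Y$ is as in \eqref{chaos} and the four relevant flattenings are $O(n^{-1/2})$. Since $\|\Gamma_h\|_1\le Cn$, \eqref{scales} gives
\[ |\EE\ip{\nabla^4F(h)}{\Ka}|\le Cs^{-2}\sqrt n\log N=o(n). \]
This proves \eqref{goal}. \hfill$\Box$

\section{Large deviations for $x_N^*$}\label{sec:ldp}

We can now define the rate and state our theorem precisely.

\begin{defi}
For $x>r$, $G=G(x)$, $m\in\RR^N$ and a symmetric matrix $\Delta\ge0$, let
\[ J_x(m,\Delta)=\frac12\Big[\ip{G^{-1}}{mm^T+\Delta}-\log\det(1+G^{-1}\Delta)\Big]-\frac18q(m,\Delta). \]
The pair $(m,\Delta)$ is \emph{$L$-admissible} if
\[ |m|^2+\tr\Delta\le Ln,\qquad\|\Delta\|\le L,\qquad J_x(m,\Delta)\le-n. \]
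With the convention $\inf\emptyset=+\infty$, we set
\[ I_{N,L}(x)=\frac1n\,\inf_{(m,\Delta)\ L\text{-admissible}}\ \max_{0\le t\le1}J_x(\sqrt t\,m,t\Delta). \]
\end{defi}

The first term of $J_x$ is the relative entropy of $\mathcal N(m,G+\Delta)$ with respect to $\mathcal N(0,G)$. The vector $m$ describes the part of the eigenvector which points in a fixed direction. The matrix $\Delta$ is the covariance of the rest. Since $Q(m)=\ip{m}{\eta(mm^T)m}$, the function $J_x$ depends only on $G$ and $\eta$.

\begin{theo}\label{main}
Assume \eqref{H}.\\
$\bullet$ For every $x>r$ and every $a_*<\infty$,
\begin{equation}\label{mainlimit}
\lim_{L\to\infty}\limsup_{N\to\infty}\Big|\min\Big(-\frac1n\log\PP(x_N^*\ge x),a_*\Big)-\min\big(I_{N,L}(x),a_*\big)\Big|=0 .
\end{equation}
$\bullet$ Suppose that for every $x>r$
\begin{equation}\label{conv}
\lim_{L\to\infty}\liminf_{N\to\infty}I_{N,L}(x)=\lim_{L\to\infty}\limsup_{N\to\infty}I_{N,L}(x)=:I(x).
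\end{equation}
Suppose also that, for every $\epsilon>0$, the number of eigenvalues of $X$ above $r-\epsilon$ tends to infinity in probability. Put $I(r)=0$, and $I=+\infty$ on $(-\infty,r)$. Then $x_N^*$ satisfies a large deviation principle in the scale $n$, and $I$ is its good rate function.
\end{theo}

\begin{rmk}
Hypothesis \eqref{H} does not relate the covariances for different $N$, so a convergence assumption is unavoidable. By \eqref{mainlimit}, condition \eqref{conv} is necessary and sufficient for $a_N(x)$ to converge. By Helly's theorem it always holds along a subsequence. The rate is finite as soon as $\Var\ip u{Xu}\ge c/n$ for some unit vectors $u$.
\end{rmk}

The first assertion is a consequence of the two following bounds, since $I_{N,L}$ is nonincreasing in $L$.

\begin{prop}\label{bounds}
Let $x>r$ and $a_*<\infty$.
\begin{enumerate}
\item[(a)] For fixed $L$, along any subsequence on which $I_{N,L}(x)\le a_*$, we have $a_N(x)\le I_{N,L}(x)+o(1)$.
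\item[(b)] For every $\epsilon>0$ there is $L$ such that, along any subsequence on which $a_N(x)\le a_*$, we have $I_{N,L}(x)\le a_N(x)+\epsilon+o(1)$.
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition \ref{bounds}}
\mbox{}\\

If $X$ is deterministic, both rates are infinite. We leave this case aside. We need some regularity of $a_N$.

\begin{lem}\label{concave}
For every $y_0>r$, the function $\sqrt{a_N}$ is, on $[y_0,\infty)$, uniformly within $o(1)$ of a nonnegative concave function. In particular,
\begin{equation}\label{shift}
\sqrt{a_N(x-4\delta)}\ge\Big(1-\frac{8\delta}{x-r}\Big)\sqrt{a_N(x)}-o(1).
\end{equation}
\end{lem}

\begin{proof}
Let $\Phi$ be the standard normal distribution function. Ehrhard's inequality \cite{Ehr} states that $\Phi^{-1}\circ\gamma$ is concave under Minkowski combinations of convex sets. As $x_N^*$ is convex in $g$, the function $y\mapsto\Phi^{-1}(\PP(x_N^*<y))/\sqrt{2n}$ is concave. By \eqref{free}, it is nonnegative on $[y_0,\infty)$ for large $N$. We conclude with $\sqrt{-\log(1-\Phi(t))}=t/\sqrt2+O(1)$ for $t\ge0$. For \eqref{shift}, take $y_0=(x+r)/2$.
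\end{proof}

Given a pair $(m,\Delta)$, we write $J(t)=J_x(\sqrt t\,m,t\Delta)$ and
\[ \tilde\Delta=G^{-1/2}\Delta G^{-1/2},\qquad U_t=G^{1/2}(1+t\tilde\Delta)^{1/2}G^{-1/2}. \]
Thus $U_tGU_t^T=G+t\Delta$, and
\begin{equation}\label{Jt}
J(t)=\frac t2\ip{G^{-1}}{mm^T+\Delta}-\frac{t^2}8q(m,\Delta)-\log\det U_t .
\end{equation}
For $y\ge0$, the functions $u\mapsto(1+u^2y)^{\pm1/2}$ are $\sqrt y$-Lipschitz and differ from $1$ by at most $u^2y$. The function $u\mapsto u(1+u^2y)^{-1/2}$ is $1$-Lipschitz. Since $\tr\tilde\Delta=O(n)$ below, these remarks show that the two paths we use consist of fields and satisfy \eqref{path}, with $c_1$ independent of $\delta$.\\

\noindent$\bullet$ \textbf{Proof of (a).}
Choose an $L$-admissible pair with $\max_{[0,1]}J\le nI_{N,L}(x)+1$. Take $\nu=\gamma$. Then $\La(\phi_0)=0$ with probability tending to one, and $\Wa(\phi_0)=0$. Put
\[ \chi_u=U_{u^2}\phi_0+um . \]
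By Lemma \ref{transport} and \eqref{Jt}, $\chi_u\prec J(u^2)/n$. We apply Proposition \ref{barrier}. As $J(1)/n\le-1$, its first assertion forces $j<p$ for large $N$. Its second assertion then gives
\[ a_N(x-4\delta)\le I_{N,L}(x)+o(1). \]
We conclude by \eqref{shift}, letting $\delta$ go to zero.\\

\noindent$\bullet$ \textbf{Proof of (b): choice of the pair.}
Let $\nu_0$ be $\gamma$ conditioned on $\{x_N^*\ge x\}$. Let $\psi$ be a measurably chosen top eigenvector of $X$, with $|\psi|^2=n$. Proposition \ref{wick} provides $\nu\le e^{na_N(x)+o(n)}\gamma$ and a pair $(m,\Delta)$ with $|m|^2+\tr\Delta=n$. None of these depends on $\delta$.

Under Talagrand's coupling,
\[ n\,(x-x_N^*(g^\circ))\le\ip{\psi}{(X-X^\circ)\psi}\le|g-g^\circ|\sqrt{Q(\psi)}. \]
Since $Q(\psi)\le c_0n$, Proposition \ref{wick} gives $\EE Q(\psi)=q(m,\Delta)+o(n)$. Taking expectations and using \eqref{free}, we get for large $N$
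\[ q(m,\Delta)\ge\frac{(x-r)^2}{4(a_*+1)}\,n . \]
By \eqref{Jt}, there is $t_*$, depending only on $c_0,x,r,a_*$, such that $J(t_*)\le-2n$.\\

\noindent$\bullet$ \textbf{Adding mass on the top eigenvector is free.}
Fix $t\in[0,t_*]$ and let $\phi_t=\phi_0+\sqrt t\,\psi$. Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $X$. Let $z_j$ be the coordinates of $z$ in an eigenbasis whose first vector is $\psi/\sqrt n$. Given $g$, they are independent standard Gaussian variables. From the definition of $\ell$,
\[ \La(\phi_t)=\log\frac{d\nu}{d\gamma}-\frac1{2\delta}\sum_j(\lambda_j-x+\delta)_+(z_j^2-1)+(x-\lambda_1)\Big(\sqrt{\frac{tn}\delta}\,z_1+\frac{tn}2\Big). \]
On $\Omega$ we have $\sum_j(\lambda_j-x+\delta)_+^2\le\|X-X^\circ\|_2^2=\OP(1)$. Moreover $\lambda_1\ge x$. Therefore
\begin{equation}\label{Lphi}
\La(\phi_t)\le na_N(x)+\oP(n).
\end{equation}

\noindent$\bullet$ \textbf{Transporting back.}
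Let
\[ \phi_t'=U_t^{-1}(\phi_t-\sqrt t\,m)=U_t^{-1}\phi_0+\zeta,\qquad \zeta=\sqrt t\,U_t^{-1}(\psi-m). \]
The vector $\zeta$ is centered, with covariance $\Gamma=tU_t^{-1}\Delta(U_t^{-1})^T$. The matrix $D$ attached to $\phi_t'$ is $U_t^{-1}G(U_t^{-1})^T-G=-\Gamma$. By Proposition \ref{wick},
\[ \Wa(\phi_t')=\frac12\ip{G^{-1}}{\Gamma-\Gamma}-\frac18(2-4+2)\ip{\Gamma}{\eta(\Gamma)}+\oP(n)=\oP(n). \]
The same proposition and \eqref{Jt} give $\Wa(\phi_t)=J(t)+\log\det U_t+\oP(n)$. With \eqref{Lphi}, Lemma \ref{transport} yields
\[ \phi_t'\prec a_N(x)-J(t)/n . \]

We apply Proposition \ref{barrier} to $\chi_u=\phi'_{t_*u^2}$. The function $J/n$ is Lipschitz on $[0,t_*]$, uniformly in $N$ and $\delta$. The first assertion therefore gives
\[ J(t_*u^2)/n\le a_N(x)+C/p+o(1)\qquad\text{for }u\le j/p . \]
If $j<p$, the second assertion and \eqref{shift} give
\[ J(t_*j^2/p^2)/n\le a_N(x)-a_N(x-4\delta)+o(1)\le\frac{16a_*\delta}{x-r}+o(1). \]
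Now $J(t)/t^2$ is nonincreasing, because
\[ \frac{ty-\log(1+ty)}{t^2}=\int_0^1\frac{y^2w}{1+tyw}\,dw . \]
Since $j/p\ge u_0$, we deduce that
\[ J(t_*u^2)/n\le\frac{16a_*\delta}{u_0^4(x-r)}+o(1)\qquad\text{for }j/p<u\le1 . \]
Recall that neither $J$ nor $u_0$ depends on $\delta$. Letting $N\to\infty$, then $p\to\infty$, then $\delta\to0$, we obtain
\begin{equation}\label{height}
\max_{0\le t\le t_*}J(t)\le na_N(x)+o(n).
\end{equation}

\noindent$\bullet$ \textbf{Making the pair admissible.}
So far we only know that $\|\Delta\|=o(n)$. We move the large eigenvalues of $\Delta$ into the mean. For $L_0\ge2$, write $\Delta=\Delta_1+\Delta_2$, where $\Delta_2$ is the spectral part above $L_0$. It has rank at most $n/L_0$ and trace at most $n$. By concavity of the logarithm, for $t\le t_*$,
\[ 0\le\log\det(G+t\Delta)-\log\det(G+t\Delta_1)\le\frac n{L_0}\log(1+Ct_*L_0). \]
We fix $L_0$ so that the right side is at most $\min(\epsilon,1)\,n$.

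Let $m_1=m+\Delta_2^{1/2}z$, and consider $|m_1|^2$, $\ip{m_1}{G^{-1}m_1}$ and $q(m_1,\Delta_1)$. Their gradients in $m_1$ are bounded by $C(|m_1|+|m_1|^3/n)$. So their variances are $O(n\|\Delta\|)=o(n^2)$. By Fact \ref{ineq}(c) and $|\Delta_2|_K^2=o(n)$, their means are
\[ |m|^2+\tr\Delta_2,\qquad\ip{G^{-1}}{mm^T+\Delta_2},\qquad q(m,\Delta)+o(n). \]
Fix a value of $m_1$ for which all three are within $o(n)$ of their means. Then, uniformly in $t\le t_*$,
\[ J_x(\sqrt t\,m_1,t\Delta_1)\le J(t)+\tfrac12\min(\epsilon,1)\,n+o(n). \]
For large $N$, the pair $(\sqrt{t_*}\,m_1,t_*\Delta_1)$ is thus $L$-admissible with $L=t_*L_0$. Together with \eqref{height}, this proves (b). \hfill$\Box$

\subsection{Proof of Theorem \ref{main}}
\mbox{}\\

Only the second assertion remains. By \eqref{mainlimit} and \eqref{conv}, $a_N(x)\to I(x)$ for every $x>r$. Gaussian concentration and \eqref{free} give $I(x)\ge(x-r)^2/(2c_0)$.

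By Lemma \ref{concave}, either $I$ is infinite on the whole of $(r,\infty)$, or $\sqrt I$ is finite and concave there. In the second case $\sqrt I$ is also nondecreasing and unbounded. So $I$ is continuous and strictly increasing on $(r,\infty)$, and
\[ \frac1n\log\PP(x\le x_N^*<y)\to-I(x)\qquad\text{for }r<x<y . \]
In both cases $I$ has compact level sets.

The assumption on the number of eigenvalues and \eqref{free} show that $x_N^*\to r$ in probability. Finally, the function $g\mapsto\|(X-r+\epsilon)_+\|_2$ is $\sqrt{c_0/n}$-Lipschitz. Its median tends to infinity, and it vanishes on $\{x_N^*\le r-\epsilon\}$. By Gaussian concentration,
\[ \frac1n\log\PP(x_N^*\le r-\epsilon)\to-\infty . \]
These estimates give the upper bound for closed sets and the lower bound for open sets. \hfill$\Box$

\section{Proof of Corollary \ref{extremal}}\label{sec:cor}

We may assume that $n$ is an integer. Here $A_0=0$ and $\eta(1)\le1$, so $r_N\le2$. Let $b=(x-\sqrt{x^2-4})/2$. By \eqref{dyson}, $\|G(y)\|+\|G(y)\|^{-1}\ge y$ for $y>2$. Since $\|G(y)\|$ is continuous and vanishes at infinity, it follows that $G\le b$. Put
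\[ \kappa(y)=y-\log(1+y),\qquad h(y)=\frac12\kappa\Big(\frac yb\Big)-\frac{y^2}4,\qquad y_*=\frac1b-b . \]
The function $h$ increases on $[0,y_*]$ and then decreases to $-\infty$. Its maximum is
\[ h(y_*)=\frac14(b^{-2}-b^2)+\log b=I_{\rm GOE}(x). \]

Let $(m,\Delta)$ be $L$-admissible. Let $d_1\ge d_2\ge\cdots$ be the eigenvalues of $\Delta$, completed by zeros, and let $\mu=(|m|^2+d_1+\dots+d_n)/n$. Write $\Delta=P+\Delta'$ with $P=(\Delta-d_n)_+$, so that $|m|^2+\tr P=n(\mu-d_n)$. By assumption $Q(u)\le2|u|^4/n$. Fact \ref{ineq}(c) then gives
\[ q(m,P)\le\EE\,Q(m+P^{1/2}z)\le2n(\mu-d_n)^2+O(1). \]
Since $\eta(\Delta')\le d_n$ and $\ip{\Delta'}{\eta(\Delta')}\le\|\Delta'\|_2^2=nd_n^2+\sum_{j>n}d_j^2$, we get
\begin{align*}
q(m,\Delta)&=q(m,P)+4\ip{mm^T+P}{\eta(\Delta')}+2\ip{\Delta'}{\eta(\Delta')}\\
&\le2n\mu^2+2\sum_{j>n}d_j^2+O(1).
\end{align*}

The first term of $J_x$ is a relative entropy. It can only decrease when $G$ is replaced by $b$, as this amounts to convolving both laws with $\mathcal N(0,b-G)$. Using $\kappa'\le1$ and the convexity of $\kappa$, we obtain, for $t\in[0,1]$,
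\[ J_x(\sqrt t\,m,t\Delta)\ge n\,h(t\mu)+\sum_{j>n}h(td_j)-O(1). \]
As $d_j\le\mu$ for $j>n$, the sum is nonnegative when $t\mu\le y_*$. The condition $J_x(m,\Delta)\le-n$ therefore forces $\mu>y_*$ for large $N$. Choosing $t=y_*/\mu$ gives $I_{N,L}(x)\ge I_{\rm GOE}(x)-o(1)$. The first assertion follows from \eqref{mainlimit}.

If $\eta(1)=1$, then by \eqref{dyson} the smallest eigenvalue $b'$ of $G$ satisfies $b'+1/b'\le x$. Hence $b'\ge b$ and $G=b$. For $m=0$ and $\Delta=y\cdot1$ we get $J_x(0,t\Delta)=Nh(ty)$. When $n/N\to1$, this pair is $L$-admissible for $y$ and $L$ large. So $I_{N,L}(x)\le I_{\rm GOE}(x)+o(1)$, which gives the second assertion. \hfill$\Box$

\end{document}
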